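\documentclass[11pt,oneside,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\db{{\bar{\partial}}}
\newcommand\cN{{\mathcal N}}
\newcommand\cM{{\mathcal M}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{The Fr\"olicher spectral sequence of compact pluriclosed threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fr\"olicher spectral sequence of every compact complex threefold with a pluriclosed (SKT) metric degenerates at the second page, and we give a pluriclosed nilmanifold of complex dimension four for which it does not. Popovici's conjecture on SKT manifolds is therefore true precisely in complex dimension at most three. For threefolds much more holds: all the differentials vanish, except possibly $d_1\colon E_1^{0,1}\to E_1^{1,1}$ and its Serre dual, which have rank at most one. We determine all the zigzags of length at least two in the double complex of forms, and we show that the $\partial\db$-lemma holds if and only if the torsion $3$-form of the metric is exact. In particular, no complex structure on $S^6$, $S^1\times S^5$ or $S^2\times S^4$ admits a pluriclosed metric.
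\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

\noindent
Let $X$ be a compact complex manifold. Its Dolbeault cohomology is related to its de Rham cohomology by the Fr\"olicher spectral sequence $\{E_r^{*,*}(X),d_r\}_{r\geq1}$ \cite{Fro}, which we abbreviate as FSS. All the differentials $d_r$ vanish if $X$ is K\"ahler, and also if $X$ is a surface \cite{BHPV}, whereas in general they can be non-zero on arbitrarily high pages \cite{BR}. It is natural to ask how much degeneration can be forced by a Hermitian metric satisfying a condition weaker than the K\"ahler one.

A Hermitian metric $F$ is \emph{pluriclosed}, or \emph{SKT}, if $\partial\db F=0$; equivalently, its torsion $3$-form $d^cF=i(\db-\partial)F$ is closed. Every compact complex surface has such a metric \cite{Gau}. Popovici obtained $E_2(X)=E_\infty(X)$ under smallness assumptions on the torsion \cite{Pop1,Pop2}, and conjectured that the existence of a pluriclosed metric is enough \cite[Conjecture 1.3]{Pop1}. Latorre, Ugarte and Villacampa \cite{LUV} disproved the conjecture in complex dimension $18$, using a complex structure on ${\rm SO}(9)$ due to Pittie \cite{Pit}. Kasuya and Stelzig \cite{KS} constructed, for each $r\geq 2$, pluriclosed nilmanifolds with $d_r\neq0$, possibly of large dimension.

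These examples leave aside complex dimension three, which is the first one where the question arises. There the conjecture holds for nilmanifolds, by the classification in \cite{COUV}. For arbitrary pluriclosed threefolds, the general results that we know of concern forms of low degree: holomorphic $1$-forms are closed (Jost and Yau \cite{JY}), and the Aeppli and Bott-Chern numbers in bidegree $(0,1)$ differ by at most one (Chiose and R\u{a}sdeaconu \cite{CR}). Under the stronger Hermitian-symplectic hypothesis, the $\partial\db$-lemma for $1$-forms and $(1,1)$-forms is treated by Papayanov \cite{Pap}. We also mention the Hodge theory for the twisted cohomology of SKT manifolds developed by Cavalcanti \cite{Cav}.

Our aim is to settle Popovici's conjecture in every dimension. We prove in Theorem~\ref{th-FSS} that \emph{the FSS of every compact pluriclosed threefold degenerates at the second page}. No homogeneity or smallness is assumed, and the conclusion is much stronger than the conjectured one: \emph{the only differentials that can be non-zero are $d_1\colon E_1^{0,1}\to E_1^{1,1}$ and $d_1\colon E_1^{2,2}\to E_1^{3,2}$, and their rank is at most one}. Thus $E_1=E_\infty$ if and only if $b_1=h^{1,0}+h^{0,1}$. On the other hand, Proposition~\ref{prop-dim4} provides a pluriclosed nilmanifold of complex dimension four with $d_2\neq0$. Hence \emph{the conjecture is true in complex dimension $n$ if and only if $n\leq3$} (Theorem~\ref{th-Popovici}).

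The degeneration is part of a structure theorem, similar to the one that holds for surfaces. We divide pluriclosed threefolds into five types according to the behaviour of their $1$-forms. For each type, Theorem~\ref{th-zigzags} lists all the indecomposable summands of the double complex $(\Omega^{*,*}(X),\partial,\db)$ that violate the $\partial\db$-lemma. It follows that \emph{a compact pluriclosed threefold satisfies the $\partial\db$-lemma if and only if the class $[d^cF]\in H^3_{dR}(X,\R)$ is zero} (Corollary~\ref{cor-ddbar}). This gives a purely topological obstruction to pluriclosed metrics (Corollary~\ref{cor-top}). It excludes, for instance, every complex structure on $S^6$, such as the one announced in \cite{Alp}.

The proof has a linear part and a non-linear part. The linear part rests on an identity (Lemma~\ref{lem-identity}) showing that the intersection form has a sign on the $(2,1)$-forms $\partial(fF)$, where $f$ is a function: all the torsion terms cancel. An index computation then produces a maximal semipositive subspace of $\Omega^{2,1}(X)$, which serves as a substitute for the Hodge-Riemann relations. The non-linear part shows that the torsion class is not zero when the $\partial\db$-lemma fails. It uses the complex Monge-Amp\`ere equation in the manner of Chiose \cite{Ch} and Popovici \cite{Pop3}, the volume bound of Angella, Guedj and Lu \cite{AGL}, and the gluing argument of Demailly and P\u{a}un \cite{DP}.

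The five types are defined in Section~\ref{sec-types}. Sections~\ref{sec-HR} and~\ref{sec-torsion} contain the linear and the non-linear part, respectively. In Section~\ref{sec-FSS} we compute the FSS and the double complex, and Section~\ref{sec-dim4} deals with higher dimensions. A lemma needed in one exceptional case is proved in the Appendix.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{One-forms and the five types of pluriclosed threefolds}\label{sec-types}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent
In this section we fix the notation and study the $\partial\db$-closed $(1,0)$-forms on a pluriclosed threefold. All manifolds are assumed to be connected.

Let $X$ be a compact complex manifold with $\dim_\C X=n$, and write $\Omega^{p,q}=\Omega^{p,q}(X)$. The Bott-Chern and Aeppli cohomologies are
$$
H^{*,*}_{BC}=\frac{\ker\partial\cap\ker\db}{\im\partial\db},\qquad\qquad H^{*,*}_{A}=\frac{\ker\partial\db}{\im\partial+\im\db},
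$$
and $X$ satisfies the \emph{$\partial\db$-lemma} if the natural map $H_{BC}^{*,*}\to H_A^{*,*}$ is injective. The forms in $\im\partial+\im\db$ will be called \emph{Aeppli-exact}. By Stokes' theorem, they integrate to zero against closed forms of pure type.

By \cite{CFGU}, a class in $E_r^{p,q}(X)$ is represented by a $(p,q)$-form $\eta_{p,q}$ for which there are forms $\eta_{p+j,q-j}$ of bidegree $(p+j,q-j)$, $1\leq j\leq r-1$, with
\begin{equation}\label{eq-dr}
d\,(\eta_{p,q}+\eta_{p+1,q-1}+\cdots+\eta_{p+r-1,q-r+1})=\partial\eta_{p+r-1,q-r+1},
\end{equation}
and $d_r[\eta_{p,q}]$ is the class of the form \eqref{eq-dr}. The $\db$-exact forms represent zero on every page. Moreover, Serre duality holds on every page \cite{Ste,Mil}, so the differential $d_r$ leaving $E_r^{p,q}$ has the same rank as the one arriving at $E_r^{n-p,n-q}$.

We will use the following standard facts, where $F$ is any Hermitian metric on $X$.

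\begin{enumerate}
\item[(a)] There is a real function $u$, unique up to an additive constant, with $\partial\db(e^uF^{n-1})=0$ \cite{Gau}. The \emph{degree} of a $(1,1)$-form $\eta$ is $\deg_F\eta=\int_X\eta\wedge e^uF^{n-1}$. If $\eta$ is real, there is a real function $\varphi$ such that $(\eta+i\partial\db\varphi)\wedge F^{n-1}=c\,F^n$, where $c=\deg_F\eta/\deg_FF$.
\item[(b)] A real $(1,1)$-form $\eta$ with $\eta\wedge F^{n-1}=0$ satisfies $\eta^2\wedge F^{n-2}\leq0$. For $n=3$, one has $\tau\wedge\bar\tau\wedge F\geq0$ if $\tau\in\Omega^{2,0}$, and $i\,\Phi\wedge\bar\Phi\leq0$ if $\Phi\in\Omega^{2,1}$ is \emph{primitive}, i.e. $F\wedge\Phi=0$. In each case equality holds only at the zeros of the form.
\item[(c)] A $\partial$-exact holomorphic $n$-form $\Psi$ is zero, because $\int_X\Psi\wedge\bar\Psi=0$.
\end{enumerate}

From here to the end of Section~\ref{sec-FSS}, \emph{$X$ is a compact complex threefold and $F$ is a pluriclosed metric on $X$}. Since $\partial\db F=0$, the \emph{intersection form}
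$$
(\kappa,\kappa')=\int_X\kappa\wedge\kappa'\wedge F
$$
is a well-defined symmetric bilinear form on $H^{1,1}_{BC}$. It satisfies a Hodge index theorem, with the same proof as on surfaces (compare \cite{Bu}).

\begin{lemma}\label{lem-index}
The intersection form is negative definite on the real classes of degree zero. If $\kappa,\kappa'$ are real classes with positive degree and non-negative square, then $(\kappa,\kappa')\geq0$, and equality implies that they are proportional and have square zero.
\end{lemma}

\begin{proof}
The first assertion follows from (a) and (b). For the second one, apply the first to $\kappa-s\kappa'$, where $s=\deg_F\kappa/\deg_F\kappa'>0$.
\end{proof}

In particular, a non-zero real class with non-negative square has non-zero degree. Let $V$ be the space of holomorphic $1$-forms on $X$, so that $\dim V=h^{1,0}$. It injects into $H_A^{1,0}$, because pluriharmonic functions are constant. We put
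$$
\delta=\dim H_A^{1,0}-h^{1,0}.
$$
The next lemma is known \cite{JY,CR}; we include the proof because we need its details.

\begin{lemma}\label{lem-one-forms}
Every form in $V$ is closed. A $\partial\db$-closed $(1,0)$-form $\beta$ belongs to $V+\partial\Omega^{0,0}$ if and only if $\deg_F\db\beta=0$. In particular, $\delta\in\{0,1\}$.
\end{lemma}

\begin{proof}
If $\partial\db\beta=0$, then $\db\beta$ is closed and
\begin{equation}\label{eq-beta}
\partial\db(\beta\wedge\bar\beta)=\db\beta\wedge\partial\bar\beta-\partial\beta\wedge\db\bar\beta.
\end{equation}
Integrating against $F$ we get
\begin{equation}\label{eq-trace}
(\Real\db\beta,\Real\db\beta)+(\Imag\db\beta,\Imag\db\beta)=\int_X\partial\beta\wedge\overline{\partial\beta}\wedge F\geq0.
\end{equation}
If $\deg_F\db\beta=0$, Lemma~\ref{lem-index} gives $\partial\beta=0$ and $\db\beta=\db\partial g$ for some function $g$. Hence $\beta-\partial g$ is holomorphic and closed. The converse is clear.
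\end{proof}

When $\delta=1$, we fix a $\partial\db$-closed $(1,0)$-form $\alpha\notin V+\partial\Omega^{0,0}$ and consider the closed forms
$$
\sigma=\partial\alpha\in\Omega^{2,0},\qquad\qquad \Theta=\db\alpha\in\Omega^{1,1}.
$$
Let $\Pi\subset H^{1,1}_{BC}$ be the real vector space of the classes of the forms $\Real(c\,\Theta)$, $c\in\C$. These forms are Aeppli-exact, and $\deg_F$ is not identically zero on $\Pi$. Any other choice of $\alpha$ is of the form $c\,\alpha+a+\partial g$, with $c\in\C^*$ and $a\in V$, so the following definition only depends on $X$.

\begin{definition}\label{def-types}
We say that $X$ is of \emph{type} 0 if $\delta=0$. If $\delta=1$, we say that $X$ is of

\smallskip
\begin{tabular}{ll}
\emph{type} I, if $\sigma=0$ and $\dim\Pi=1$;\qquad\qquad & \emph{type} II, if $\sigma=0$ and $\dim\Pi=2$;\\[2pt]
\emph{type} III, if $\sigma\neq0$ and $\dim\Pi=1$; & \emph{type} IV, if $\sigma\neq0$ and $\dim\Pi=2$.
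\end{tabular}
\end{definition}

Let us apply \eqref{eq-trace} to $\alpha$. In type I the line $\Pi$ is isotropic. Replacing $\alpha$ by $c\,\alpha+\partial g$, \emph{we will always assume in type {\rm I} that $\Theta=d\alpha$ is a real form of positive degree}. In type II the matrix of the intersection form in the basis $\Real\Theta,\Imag\Theta$ has trace zero, and $\Pi$ contains a negative line by Lemma~\ref{lem-index}, so the signature on $\Pi$ is $(1,1)$. In types III and IV the right hand side of \eqref{eq-trace} is positive. Therefore, \emph{in types {\rm II}, {\rm III} and {\rm IV} the space $\Pi$ contains a class of positive square}.

For $a\in V$, the form $\sigma\wedge a=\partial(\alpha\wedge a)$ is holomorphic. By (c),
\begin{equation}\label{eq-sigma-a}
\sigma\wedge a=0\qquad\text{and}\qquad \Theta\wedge a=\db(\alpha\wedge a)=d(\alpha\wedge a).
\end{equation}

Recall that $F$ is \emph{Hermitian-symplectic} if it is the $(1,1)$-component of a closed real $2$-form \cite{ST}. Such a $2$-form is symplectic.

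\begin{lemma}\label{lem-HS}
If $\partial F$ is $\partial\db$-exact, then $F$ is Hermitian-symplectic and $\delta=0$.
\end{lemma}

\begin{proof}
Let $\partial F=\partial\db\beta$. The real $(1,1)$-form $\kappa=F-\db\beta-\partial\bar\beta$ is closed, and so is $\kappa+d(\beta+\bar\beta)=F+\partial\beta+\db\bar\beta$. As $F-\kappa$ is Aeppli-exact,
$$
(\kappa,\kappa)=\int_X\kappa^3=\int_X(F+\partial\beta+\db\bar\beta)^3=\int_X \big(F^3+6\,F\wedge\partial\beta\wedge\db\bar\beta\big)>0.
$$
If $\delta=1$, there is a non-zero class $L\in\Pi$ with $(L,L)\geq0$. Since $L$ is Aeppli-exact, $(L,\kappa)=\int_XL\wedge\kappa^2=0$. This contradicts Lemma~\ref{lem-index} applied to $\pm L$ and $\pm\kappa$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Hodge-Riemann inequality in bidegree $(2,1)$}\label{sec-HR}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent
In this section we find all the closed $(2,1)$-forms that are Aeppli-exact. We work with the indefinite Hermitian form
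$$
\langle\Phi,\Phi'\rangle=i\int_X\Phi\wedge\overline{\Phi'},\qquad \Phi,\Phi'\in\Omega^{2,1}.
$$
It is negative definite on the space $P$ of primitive forms, whereas $\|\beta\|^2=\langle F\wedge\beta,F\wedge\beta\rangle$ defines a norm on $\Omega^{1,0}$. Put $B=\partial\db\,\Omega^{1,0}$ and
$$
W=\{\,\partial\db\beta+\partial(fF)+F\wedge a\ \mid\ \beta\in\Omega^{1,0},\ f\in\Omega^{0,0},\ a\in V\,\}.
$$

\begin{lemma}\label{lem-identity}
For $w=\partial\db\beta+\partial(fF)+F\wedge a\in W$ we have
\begin{equation}\label{eq-identity}
2\,\langle w,w\rangle=\|\partial f+a\|^2+\|a\|^2+\|\partial\bar f\|^2.
\end{equation}
Hence $\langle w,w\rangle\geq0$, with equality if and only if $a=0$ and $f$ is constant. Moreover, $B+\C\,\partial F$ is orthogonal to $F\wedge V$.
\end{lemma}

\begin{proof}
All the forms in $W$ are $\partial\db$-closed, so $B$ is orthogonal to $W$ and we can take $\beta=0$. Write $\partial(fF)=x+y$, with $x=F\wedge\partial f$ and $y=f\,\partial F$. If $f$ is real, then $\partial\db F=0$ gives
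$$
0=i\int_X\partial\,(f^2F\wedge\db F)=2\langle x,y\rangle+\langle y,y\rangle,
$$
and therefore $\langle x+y,x+y\rangle=\langle x,x\rangle=\|\partial f\|^2$. For real $f_1$ and $f_2$, the number
$$
\langle\partial(f_1F),\partial(f_2F)\rangle=-\int_Xf_1F\wedge i\partial\db(f_2F)
$$
is real. So for $f=f_1+if_2$ the mixed terms cancel, and
$$
\langle\partial(fF),\partial(fF)\rangle=\|\partial f_1\|^2+\|\partial f_2\|^2=\tfrac12\big(\|\partial f\|^2+\|\partial\bar f\|^2\big).
$$
Since $a$ is closed, we also have $0=i\int_X\partial(fF^2\wedge\bar a)=\langle x,F\wedge a\rangle+2\langle y,F\wedge a\rangle$, that is,
$$
\langle\partial(fF),F\wedge a\rangle=\tfrac12\,\langle F\wedge\partial f,F\wedge a\rangle.
$$
The last two formulas give \eqref{eq-identity}, and the last one with $f=1$ gives $\langle\partial F,F\wedge a\rangle=0$.
\end{proof}

In particular $W\cap P=0$. Next we prove that $W$ is as large as possible.

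\begin{proposition}\label{prop-max}
We have $\Omega^{2,1}=W\oplus P$. Moreover, $\partial F\in B$ if and only if $\delta=0$.
\end{proposition}

\begin{proof}
Let $\partial^*\colon\Omega^{1,0}\to\Omega^{0,0}$ be the formal adjoint of $\partial$, where a $(1,0)$-coframe is declared orthonormal if $F=i\sum\omega^{k}\wedge\bar\omega^k$. Consider
$$
D\colon\Omega^{1,0}\longrightarrow W,\qquad D\beta=\partial\db\beta+\tfrac i2\,\partial\big((\partial^*\beta)\,F\big).
$$
At the covector $\omega^1+\bar\omega^1$, the principal symbols of $\partial\db$ and $\partial\partial^*$ on $(1,0)$-forms are the product by $-\omega^{1}\wedge\bar\omega^1$ and the orthogonal projection onto $\C\,\omega^1$. Hence the symbol of $F\wedge D\colon\Omega^{1,0}\to\Omega^{3,2}$ sends $\omega^k$ to $\frac i2F^2\wedge\omega^k$ for $k=1,2,3$. Up to the isomorphism $\frac i2F^2\wedge\cdot\,$, this is the scalar symbol of a Laplacian, so $F\wedge D$ is elliptic of index zero.

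If $F\wedge D\beta=0$, then $D\beta\in W\cap P=0$. By Lemma~\ref{lem-identity} the function $\partial^*\beta$ is constant, and it vanishes because it has mean zero. Thus the kernel of $F\wedge D$ is $\ker\partial\db\cap\ker\partial^*$. This is isomorphic to $H^{1,0}_A$, since $\Omega^{1,0}=\partial\Omega^{0,0}\oplus\ker\partial^*$. Therefore
\begin{equation}\label{eq-codim}
F\wedge\im D\ \text{ has codimension }\ h^{1,0}+\delta\ \text{ in }\ \Omega^{3,2}.
\end{equation}

Suppose that $D\beta=c\,\partial F+F\wedge a$, with $c\in\C$ and $a\in V$. Lemma~\ref{lem-identity}, applied to the difference of both sides, shows that $a=0$ and that $\partial^*\beta$ is constant, hence zero. Thus $c\,\partial F=\partial\db\beta\in B$. It follows that $\dim(W/\im D)\geq h^{1,0}$, and that $\dim(W/\im D)\geq h^{1,0}+1$ if $\partial F\notin B$.

Now recall that the product by $F$ is injective on $W$. If $\partial F\notin B$, then \eqref{eq-codim} forces $\delta=1$ and $F\wedge W=\Omega^{3,2}$. If $\partial F\in B$, then $\delta=0$ by Lemma~\ref{lem-HS}, and \eqref{eq-codim} gives $F\wedge W=\Omega^{3,2}$ again. This equality means that $\Omega^{2,1}=W+P$.
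\end{proof}

Let $\cN$ be the space of closed Aeppli-exact $(2,1)$-forms. Thus $N=\cN/B$ is the kernel of $H^{2,1}_{BC}\to H^{2,1}_A$. Note that $\cN$ contains $\partial F$ and all the $d$-exact $(2,1)$-forms.

\begin{corollary}\label{cor-orth}
If $\Phi\in\cN$ is orthogonal to $F\wedge V$, then $\Phi\in B+\C\,\partial F$.
\end{corollary}

\begin{proof}
Being closed, $\Phi$ is orthogonal to the Aeppli-exact forms. So it is orthogonal to itself and to $W$. Write $\Phi=w+\Phi_0$ with $w\in W$ and $\Phi_0\in P$. Then
$$
0\geq\langle \Phi_0,\Phi_0\rangle=\langle\Phi-w,\Phi-w\rangle=\langle w,w\rangle\geq0.
$$
Hence $\Phi_0=0$, and $w\in B+\C\,\partial F$ by Lemma~\ref{lem-identity}.
\end{proof}

To remove the orthogonality hypothesis, one exceptional situation needs a separate argument. It occurs, for example, on the product of a primary Kodaira surface and a curve. The following lemma is proved in the Appendix.

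\begin{lemma}\label{lem-exceptional}
Let $a_0\in V$ be non-zero, and let $\alpha$ be a $(1,0)$-form with $d\alpha=i\,a_0\wedge\bar a_0$. Then $\alpha\wedge d\alpha$ is not $\partial\db$-exact.
\end{lemma}

When $\delta=1$, we put $U=\{[\Theta\wedge a]\mid a\in V\}$. This is a subspace of $N$ by \eqref{eq-sigma-a}, and it does not depend on the choice of $\alpha$. We also consider the sesquilinear form
$$
Q(a,b)=\langle\Theta\wedge a,F\wedge b\rangle=(\Theta,\,i\,a\wedge\bar b),\qquad a,b\in V.
$$

\begin{theorem}\label{th-N}
If $\delta=0$, then $N=0$. If $\delta=1$, then $[\partial F]\neq0$ and $N=\C\,[\partial F]\oplus U$. In types {\rm II}, {\rm III} and {\rm IV} we have $Q(a,a)\neq0$ for all $a\neq0$, and so $\dim U=h^{1,0}$.
\end{theorem}

\begin{proof}
The elements of $\cN$ are orthogonal both to closed forms and to Aeppli-exact forms. Hence, for $a\in V$ and $\beta\in\Omega^{1,0}$,
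\begin{equation}\label{eq-star}
d\big((F-\db\beta-\partial\bar\beta)\wedge a\big)=0\quad\Longrightarrow\quad\langle\cN,F\wedge a\rangle=0.
\end{equation}
If $\delta=0$, then $\partial F=\partial\db\beta$ by Proposition~\ref{prop-max}, so \eqref{eq-star} applies to every $a\in V$. Corollary~\ref{cor-orth} gives $\cN=B$.

Let $\delta=1$, so that $[\partial F]\neq0$. For $a\neq0$, the class of $i\,a\wedge\bar a$ has square zero and positive degree. In types II, III and IV some $\Real(c\,\Theta)$ has positive square and positive degree, and then $\Real\big(c\,Q(a,a)\big)>0$ by Lemma~\ref{lem-index}. In type I the same lemma shows that $Q$ is a positive semidefinite Hermitian form. So in all cases the left and right kernels of $Q$ coincide. Denoting this space by $K$, we claim that, for a suitable choice of $\alpha$,
\begin{equation}\label{eq-K}
\Theta\wedge K=0\qquad\text{and}\qquad\langle\cN,F\wedge K\rangle=0.
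\end{equation}

There is nothing to prove unless $X$ is of type I and $K\neq0$. In that case Lemma~\ref{lem-index} provides $a_0\in K$ with $[\Theta]=[i\,a_0\wedge\bar a_0]$. Adding a form $\partial g$ to $\alpha$, we get $\Theta=i\,a_0\wedge\bar a_0$. Then $K=\{a\in V\mid a\wedge a_0=0\}$, which proves the first equality in \eqref{eq-K}. The closed form $\alpha\wedge\Theta=-\partial(\alpha\wedge\bar\alpha)$ belongs to $\cN$, and the functional $b\mapsto\langle\alpha\wedge\Theta,F\wedge b\rangle$ vanishes on $K$. So this functional equals $Q(b_0,\cdot)$ for some $b_0\in V$, and Corollary~\ref{cor-orth} gives
$$
(\alpha-b_0)\wedge\Theta\in c\,\partial F+B
$$
for some $c\in\C$. By Lemma~\ref{lem-exceptional} applied to $\alpha-b_0$, we have $c\neq0$. Hence there is $\beta$ such that the real form $F'=F-\db\beta-\partial\bar\beta$ satisfies $\partial F'=c^{-1}(\alpha-b_0)\wedge\Theta$. Thus $dF'$ is a multiple of $\Theta$, and $F'\wedge a$ is closed for $a\in K$. Now \eqref{eq-star} completes the proof of \eqref{eq-K}.

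Finally, let $\Phi\in\cN$. By \eqref{eq-K} there is $a\in V$ with $\langle\Phi,F\wedge b\rangle=Q(a,b)$ for all $b\in V$. Then $\Phi-\Theta\wedge a\in B+\C\,\partial F$ by Corollary~\ref{cor-orth}, so $N=\C\,[\partial F]+U$. If $\Theta\wedge a\in B+\C\,\partial F$, then $a\in K$ by the last assertion of Lemma~\ref{lem-identity}, and $\Theta\wedge a=0$. Therefore the sum is direct.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The de Rham class of the torsion}\label{sec-torsion}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent
We have seen that $\partial F$ is not $\partial\db$-exact when $\delta=1$. In this section we prove that it is not even $d$-exact. The argument is by contradiction: if $\partial F$ were exact, then $\Theta$ would be cohomologically trivial on all the subvarieties of $X$, and this would make some classes in $\Pi$ nef. The first step is close to \cite[Lemma 3.17]{LR}.

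\begin{lemma}\label{lem-subvar}
Suppose that $\delta=1$ and $\partial F$ is $d$-exact. Every irreducible analytic subset $Z\subset X$ of dimension one or two has a resolution of singularities on which the pull-back of $\Theta$ is $\partial\db$-exact.
\end{lemma}

\begin{proof}
On the normalization of a curve, $\Theta=d\alpha$ has integral zero, so it is $\partial\db$-exact.

Let $\dim Z=2$, and let $S$ be the strict transform of $Z$ in an embedded resolution by blow-ups with smooth centers. On such a blow-up, the pull-back of $F$ becomes positive after adding a suitable closed real $(1,1)$-form (see \cite{FT}). So $S$ has a Hermitian metric $F_S$ such that $\partial\db F_S=0$ and $\db F_S$ is $d$-exact. In the rest of the proof all forms are pulled back to $S$.

By (c) we have $\sigma=0$, so $\Theta=d\alpha$ and $\int_S(\Real(c\,\Theta))^2=0$ for all $c\in\C$. By (a) and (b), $\Real(c\,\Theta)$ is $\partial\db$-exact whenever its integral against $F_S$ vanishes. Hence it suffices to prove that $\int_S\Theta\wedge F_S=0$. If not, rescale $\alpha$ so that this integral is positive. Then $\Imag\Theta$ is $\partial\db$-exact, and after adding a form $\partial g$ to $\alpha$ we can assume that $\Theta$ is real. Now $\alpha-\bar\alpha$ is closed, and
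$$
\int_S\Theta\wedge F_S=\int_S\alpha\wedge\db F_S=\int_S(\alpha-\bar\alpha)\wedge\db F_S=0,
$$
which is a contradiction.
\end{proof}

The next lemma adapts the gluing argument in \cite[Proposition 3.3]{DP}. We use that the regularized maximum of two functions preserves the condition $\eta+i\partial\db\varphi>0$ for any real $(1,1)$-form $\eta$, closed or not.

\begin{lemma}\label{lem-glue}
Suppose that $\delta=1$ and $\partial F$ is $d$-exact, and let $L=\Real(c\,\Theta)$ with $c\in\C$. For every analytic subset $Z\subsetneq X$ there is a smooth real function $\varphi_Z$ on a neighbourhood of $Z$ such that $F+L+i\partial\db\varphi_Z>0$.
\end{lemma}

\begin{proof}
We use induction on $\dim Z$, the case of a finite set being clear. By Lemma~\ref{lem-subvar} there are an analytic subset $Z'\subset Z$ of smaller dimension, such that $Z\setminus Z'$ is smooth, and a \emph{bounded} smooth real function $g$ on $Z\setminus Z'$ with $L+i\partial\db g=0$ on $Z\setminus Z'$. By \cite[Lemma 2.1]{DP} there is a quasi-plurisubharmonic function $\ell$ on $X$ which is smooth outside $Z'$ and tends to $-\infty$ along $Z'$. After multiplying it by a small constant, $F+i\partial\db\ell>0$ on $X\setminus Z'$. Then $v=g+\ell$ satisfies $F+L+i\partial\db v>0$ on the manifold $Z\setminus Z'$, and it tends to $-\infty$ along $Z'$.

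Let $O_1$ be an open neighbourhood of $Z'$ which is relatively compact in the domain of $\varphi_{Z'}$. Subtracting a constant, we can assume that $\varphi_{Z'}<v-1$ at the points of $Z$ in the boundary of $O_1$. Choose an open set $O_0$ with $Z'\subset O_0\Subset O_1$ and $v<\varphi_{Z'}-1$ on $Z\cap\overline{O}_0$. Extend $v$ smoothly to a neighbourhood in $X$ of the compact set $Z\setminus O_0$, and add a large multiple of the squared distance to $Z$. Then $F+L+i\partial\db v>0$ near this compact set. On a small neighbourhood of $Z$, define $\varphi_Z$ as $\varphi_{Z'}$ in $O_0$, as the regularized maximum of $\varphi_{Z'}$ and $v$ in $O_1\setminus O_0$, and as $v$ outside $O_1$.
\end{proof}

We will apply the following four results. Here $\eta$ is a smooth real $(1,1)$-form on $X$, not necessarily closed, and a \emph{Gauduchon form} is a $\partial\db$-closed $(2,2)$-form that is the square of a Hermitian metric.

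\begin{enumerate}
\item[(d)] \cite{TW} If $\eta>0$ and $\mu$ is a smooth positive volume form, then there are a smooth function $\varphi$ and a constant $\lambda>0$ with $\eta+i\partial\db\varphi>0$ and $(\eta+i\partial\db\varphi)^3=\lambda\,\mu$.
\item[(e)] \cite[Theorem B]{AGL} For a pluriclosed metric $F$ on a compact threefold, there is $v_->0$ such that $\int_X(F+i\partial\db\varphi)^3\geq v_-$ for all smooth $\varphi$ with $F+i\partial\db\varphi>0$.
\item[(f)] \cite[Lemme 3.3]{La} If $\int_X\eta\wedge G\geq0$ for every Gauduchon form $G$, then $\eta+i\partial\db\varphi\geq0$ for some distribution $\varphi$.
\item[(g)] \cite{Dem} If $\eta+i\partial\db\varphi\geq\varepsilon F$ for a distribution $\varphi$ and some $\varepsilon>0$, then there are an analytic subset $Z\subsetneq X$ and a smooth function $\varphi'$ on $X\setminus Z$, tending to $-\infty$ along $Z$, such that $\eta+i\partial\db\varphi'\geq\frac\varepsilon2F$.
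\end{enumerate}

\begin{proposition}\label{prop-nef}
Suppose that $\delta=1$ and $\partial F$ is $d$-exact. Let $L=\Real(c\,\Theta)$ satisfy $(L,L)\geq0$ and $\deg_FL>0$. For every $t\geq0$, the set $\cM_t$ of Hermitian metrics of the form $F+tL+i\partial\db\varphi$ is non-empty. Moreover, $\deg_{F'}L>0$ for all $F'\in\cM_t$.
\end{proposition}

\begin{proof}
Any $F'\in\cM_t$ is pluriclosed, and it defines the same intersection form as $F$, because $F'-F$ is Aeppli-exact. Lemma~\ref{lem-index} for $F'$ gives $\deg_{F'}L\neq0$. By (a), the sign of this degree is the sign of a nowhere vanishing form $(L+i\partial\db\varphi)\wedge F'^2$, so it is locally constant in $F'$. Since $\bigcup_{t\geq0}\cM_t$ is convex and contains $F$, the sign is positive.

The set of $t\geq0$ with $\cM_t\neq\emptyset$ is an interval $[0,T)$ with $T>0$. Suppose that $T<\infty$. Let $G$ be a Gauduchon form, normalized by $\int_XF\wedge G=1$. By (d), for $0\leq t<T$ there are $F_t\in\cM_t$ and $\lambda_t>0$ with
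$$
F_t^3=\lambda_t\,F\wedge G.
$$
For $t>0$ we have $\deg_{F_t}(F_t-F_0)=t\deg_{F_t}L>0$, so $F_0\wedge F_t^2<F_t^3$ at some point of $X$. At that point $F_0^3<F_t^3$, by the inequality of arithmetic and geometric means. Together with (e), this gives
\begin{equation}\label{eq-lambda}
\lambda_t\geq\lambda_0=\int_XF_0^3\geq v_-.
\end{equation}

We now use the Cauchy-Schwarz inequality as in \cite{Ch,Pop3}. The trace $s=3\,F\wedge F_t^2/F_t^3$ satisfies $F\leq s\,F_t$, hence
\begin{equation}\label{eq-CS}
1\leq\int_Xs\,F\wedge G\ \cdot\int_Xs^{-1}F\wedge G\ \leq\ \frac{3}{\lambda_t}\int_XF\wedge F_t^2\ \cdot\int_X(F+tL)\wedge G.
\end{equation}
Since $\int_XF\wedge(F_t-F)^2=t^2(L,L)$, we have
$$
\int_XF\wedge F_t^2\leq t^2(L,L)+2\int_XF^2\wedge F_t\leq T^2(L,L)+2\max_X(e^{-u})\,\deg_F(F+TL),
$$
with $u$ as in (a). This bound depends neither on $t$ nor on $G$. Let $t\to T$ in \eqref{eq-CS} and use \eqref{eq-lambda}. We obtain $\varepsilon>0$ such that $\int_X(F+TL-\varepsilon F)\wedge G\geq0$ for every Gauduchon form $G$.

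By (f) and (g), there is a smooth function $\varphi'$ outside an analytic set $Z\subsetneq X$, tending to $-\infty$ along $Z$, with $F+TL+i\partial\db\varphi'>0$. Let $\varphi_Z$ be given by Lemma~\ref{lem-glue} for the form $TL$, on a neighbourhood of the closure of an open set $O\supset Z$. For a large constant $C$, the regularized maximum of $\varphi'$ and $\varphi_Z-C$ equals $\varphi'$ near the boundary of $O$, and it equals $\varphi_Z-C$ near $Z$. Extending it by $\varphi'$ we get an element of $\cM_T$, which is a contradiction.
\end{proof}

\begin{theorem}\label{th-torsion}
If $\delta=1$, then $\partial F$ is not $d$-exact.
\end{theorem}

\begin{proof}
Suppose that $\partial F=d\psi$, where $\psi=\psi_{2,0}+\psi_{1,1}+\psi_{0,2}$. This means that
\begin{equation}\label{eq-psi}
\partial\psi_{2,0}=0,\qquad \db\psi_{2,0}+\partial\psi_{1,1}=\partial F,\qquad \db\psi_{1,1}+\partial\psi_{0,2}=0,\qquad \db\psi_{0,2}=0.
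\end{equation}
Given $L$ as in Proposition~\ref{prop-nef} and $0<\varepsilon\leq1$, there is a positive form $L_\varepsilon=L+\varepsilon F+i\partial\db\varphi_\varepsilon$. The degrees of these forms are bounded, and hence so are the integrals $\int_XL_\varepsilon\wedge F^2$. We distinguish three cases.

\smallskip
$\bullet$ \emph{Types {\rm III} and {\rm IV}.} Let $\tau$ be a $\partial$-closed $(2,0)$-form. For $c$ in a non-empty open subset of $\C$, the form $L=\Real(c\,\Theta)$ has positive square and positive degree. As $L$ is Aeppli-exact, $\int_XL_\varepsilon\wedge\sigma\wedge\bar\sigma=\varepsilon\int_XF\wedge\sigma\wedge\bar\sigma$. Therefore
$$
\Big|\int_XL_\varepsilon\wedge\tau\wedge\bar\sigma\Big|^2\leq\int_XL_\varepsilon\wedge\tau\wedge\bar\tau\ \cdot\int_XL_\varepsilon\wedge\sigma\wedge\bar\sigma=O(\varepsilon).
$$
Since $\tau\wedge\bar\sigma$ is $\partial$-closed, the integral on the left is $\int_X(L+\varepsilon F)\wedge\tau\wedge\bar\sigma$. Letting $\varepsilon\to0$ and then varying $c$, we get $\int_X\Theta\wedge\tau\wedge\bar\sigma=0$.

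The $3$-form $\xi=\alpha\wedge\bar\sigma-\bar\alpha\wedge\sigma$ satisfies $d\xi=\Theta\wedge\bar\sigma-\bar\Theta\wedge\sigma$. Taking $\tau=\psi_{2,0}$ and $\tau=\overline{\psi_{0,2}}$ above, we obtain $\int_Xd\psi\wedge\xi=-\int_X\psi\wedge d\xi=0$. However,
$$
\int_X\partial F\wedge\xi=\int_X\partial F\wedge\alpha\wedge\bar\sigma=-\int_XF\wedge\sigma\wedge\bar\sigma\neq0.
$$

\smallskip
$\bullet$ \emph{Type {\rm II}.} The signature on $\Pi$ is $(1,1)$, so we can rescale $\alpha$ in such a way that $L=\Real\Theta$ has square zero and positive degree. Then $(L,\Imag\Theta)\neq0$. For every $\partial\db$-closed $(1,1)$-form $\eta$ we have
$$
\int_XL^2\wedge\eta=\int_X(L_\varepsilon-\varepsilon F)^2\wedge\eta=\int_XL_\varepsilon^2\wedge\eta+O(\varepsilon).
$$
The choice $\eta=F$ shows that the positive forms $L_\varepsilon^2$ have mass $O(\varepsilon)$. Hence $\int_XL^2\wedge\eta=0$ for all such $\eta$, in particular for $\eta=\psi_{1,1}$, which is $\partial\db$-closed by \eqref{eq-psi}. The $3$-form $\xi=(\alpha+\bar\alpha)\wedge L$ satisfies $d\xi=2L^2$, so $\int_Xd\psi\wedge\xi=0$. However,
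$$
\int_X\partial F\wedge\xi=\int_X\partial F\wedge\bar\alpha\wedge L=-(\bar\Theta,L)=i\,(\Imag\Theta,L)\neq0.
$$

\smallskip
$\bullet$ \emph{Type {\rm I}.} Take $L=\Theta=d\alpha$ and let $\cM=\bigcup_{t\geq0}\cM_t$. If $F_t\in\cM_t$, then $F'=\frac12(F+F_t)$ belongs to $\cM$ and
$$
\int_XF'^3\geq\frac38\int_XF^2\wedge F_t\geq\frac38\,\min_X(e^{-u})\,\deg_F(F+t\,\Theta).
$$
So $\int_XF'^3$ is unbounded on $\cM$. We will contradict this by finding a bound.

Suppose first that $\partial F=\db\tau$ for some $\tau\in\Omega^{2,0}$. Then $\partial\tau=0$ by (c). For $F'\in\cM$ the form $F'-\tau-\bar\tau$ is closed and cohomologous to $F-\tau-\bar\tau$, so
$$
\int_XF'^3\leq\int_X\big(F'^3+6\,F'\wedge\tau\wedge\bar\tau\big)=\int_X(F'-\tau-\bar\tau)^3=\int_X(F-\tau-\bar\tau)^3.
$$

Suppose now that $\partial F$ is not $\db$-exact. By Theorem~\ref{th-N} and \eqref{eq-sigma-a}, every $\db$-exact element of $\cN$ then lies in $B+\Theta\wedge V$. Hence we can write
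$$
\db\psi_{2,0}=\Theta\wedge a+\partial\db\beta,\qquad\qquad \partial\psi_{0,2}=\Theta\wedge\bar b+\db\partial\overline{\beta'},
$$
with $a,b\in V$ and $\beta,\beta'\in\Omega^{1,0}$. By \eqref{eq-psi}, the $(1,1)$-form
$$
\gamma=\psi_{1,1}+\bar\alpha\wedge a+\alpha\wedge\bar b+\db\beta+\partial\overline{\beta'}
$$
satisfies $\db\gamma=0$ and $\partial\gamma=\partial F$. Thus $F+i\chi=F+\gamma-\bar\gamma$ is $\db$-closed, where $\chi=2\Imag\gamma$. Let $F'\in\cM$. Since $\deg_{F'}\Theta\neq0$, by (a) there is a real form $\chi'=\chi+s\,\Theta+i\partial\db\varphi$, with $s\in\R$, such that $\chi'\wedge F'^2=0$. The forms $F'+i\chi'$ and $F+i\chi$ have the same Dolbeault class. Using (b), we conclude that
$$
\int_XF'^3\leq\int_X\big(F'^3-3\,F'\wedge\chi'^2\big)=\Real\int_X(F'+i\chi')^3=\Real\int_X(F+i\chi)^3.
$$
In both situations the volume is bounded on $\cM$, and the proof is complete.
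\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Fr\"olicher spectral sequence and the double complex of pluriclosed threefolds}\label{sec-FSS}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent
In this section we combine Theorems~\ref{th-N} and~\ref{th-torsion} to obtain the main results. Square brackets in the next lemma denote Bott-Chern classes.

\begin{lemma}\label{lem-U}
Let $\delta=1$. Then:
\begin{enumerate}
\item[(i)] a class in $N$ is represented by a $d$-exact form if and only if it belongs to $U$;
\item[(ii)] for every $\partial\db$-closed $(1,1)$-form $\eta$ there is $c\in\C$ with $[\partial(\eta-cF)]\in U$ and $[\db(\eta-cF)]\in\overline U$;
\item[(iii)] $[\sigma\wedge\bar a]\in U$ for all $a\in V$, and $U=\{[\bar\Theta\wedge a]\mid a\in V\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq-sigma-a} and Theorems~\ref{th-N} and~\ref{th-torsion}. For (ii), choose $c$ so that $[\partial(\eta-cF)]\in U$. Then $\partial(\eta-cF)$ is $d$-exact, hence so is $\db(\eta-cF)$, and we apply the conjugate of (i).

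The first assertion in (iii) is trivial unless $X$ is of type III or IV and $a\neq0$. In that case consider the functional
$$
\Lambda(\Phi)=\int_X\Phi\wedge\bar\alpha\wedge i\,a\wedge\bar a,\qquad\Phi\in\cN.
$$
By \eqref{eq-sigma-a} the form $\bar\alpha\wedge a\wedge\bar a$ is $\db$-closed, so $\Lambda$ vanishes on $B+\Theta\wedge V$. On the other hand, $\Lambda(\partial F)=-\overline{Q(a,a)}\neq0$. Since $\sigma\wedge\bar a=\partial(\alpha\wedge\bar a)$ belongs to $\cN$ and $\Lambda(\sigma\wedge\bar a)=0$, its class lies in $U$.

For $\eta=\bar\alpha\wedge a$ we now have $[\db\eta]=[\bar\sigma\wedge a]\in\overline U$. So the constant in (ii) is zero, and $[\bar\Theta\wedge a]=[\partial\eta]\in U$. These classes fill $U$ in type I, where $\bar\Theta=\Theta$. In the other types the map $a\mapsto[\bar\Theta\wedge a]$ is injective, because $\langle\bar\Theta\wedge a,F\wedge a\rangle=\overline{Q(a,a)}$, and $\dim U=\dim V$.
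\end{proof}

\begin{theorem}\label{th-FSS}
Let $X$ be a compact complex threefold admitting a pluriclosed metric. Then $E_2(X)=E_\infty(X)$. More precisely:
\begin{enumerate}
\item[(i)] if $X$ is not of type {\rm II}, then $E_1(X)=E_\infty(X)$;
\item[(ii)] if $X$ is of type {\rm II}, then $d_1\colon E_1^{0,1}\to E_1^{1,1}$ and $d_1\colon E_1^{2,2}\to E_1^{3,2}$ have rank one, and all the other differentials on all the pages vanish.
\end{enumerate}
In particular, $b_3=\sum_{p+q=3}h^{p,q}$, and $E_1(X)=E_\infty(X)$ if and only if $b_1=h^{1,0}+h^{0,1}$.
\end{theorem}

\begin{proof}
By Serre duality it is enough to study the differentials whose target has total degree at most three. Those starting at $E_r^{0,0}$ vanish, as holomorphic functions are constant. By \eqref{eq-dr}, all the differentials with target in bidegree $(p,q)$ vanish if every $d$-exact $(p,q)$-form is $\db$-exact. We check this property in bidegrees $(3,0)$, $(2,1)$, $(1,2)$ and $(2,0)$.

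A $d$-exact $(3,0)$-form is zero by (c). A $d$-exact $(2,1)$-form lies in $B$ if $\delta=0$. If $\delta=1$, by Lemma~\ref{lem-U} it is congruent modulo $B$ to a form $\Theta\wedge a=\db(\alpha\wedge a)$, and also to a form $\bar\Theta\wedge b=\partial(\bar\alpha\wedge b)$. So it is both $\db$-exact and $\partial$-exact. By conjugation, the same is true in bidegree $(1,2)$.

Let $\partial\beta=d(\beta+\overline{\beta'})$ be a $d$-exact $(2,0)$-form, where $\beta,\beta'\in\Omega^{1,0}$. Then $\db\beta=-\partial\overline{\beta'}$ and $\partial\beta'=0$, so $\beta$ and $\beta'$ are $\partial\db$-closed. Suppose that $\partial\beta\neq0$. Then $\delta=1$ and $\sigma\neq0$, so the equation $\partial\beta'=0$ implies $\beta'\in V+\partial\Omega^{0,0}$. Hence $\deg_F\db\beta=0$, and $\partial\beta=0$ by Lemma~\ref{lem-one-forms}, a contradiction. Thus every $d$-exact $(2,0)$-form vanishes.

Only $d_1\colon E_1^{0,1}\to E_1^{1,1}$ remains. By Lemma~\ref{lem-one-forms}, we have $E_1^{0,1}=\overline V\oplus\C\,[\bar\alpha]$ in types I and II, and $E_1^{0,1}=\overline V$ otherwise. The forms in $\overline V$ are closed. In type I the form $\partial\bar\alpha=\db\alpha$ is $\db$-exact. In type II the form $\partial\bar\alpha=\bar\Theta$ is not $\db$-exact: if $\bar\Theta=\db\beta$, then $\beta$ would be $\partial\db$-closed, and the Bott-Chern class of $\bar\Theta$ would be a multiple of that of $\Theta$, against $\dim\Pi=2$. Therefore this differential has rank one in type II and vanishes in the other types.
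\end{proof}

We now describe the whole double complex. By \cite{KQ,Ste}, $(\Omega^{*,*},\partial,\db)$ is a direct sum of indecomposable double complexes, with uniquely determined multiplicities, and each of them is a \emph{square} or a \emph{zigzag}. A zigzag is a chain of one-dimensional spaces joined by isomorphisms that are alternately $\partial$ and $\db$; we denote it by the list of their bidegrees, and its \emph{length} is the number of these spaces. The $\partial\db$-lemma holds if and only if all the zigzags have length one. Each zigzag occurs with the same multiplicity as its \emph{dual}, obtained by the reflection $(p,q)\mapsto(3-p,3-q)$.

Table~1 collects the information in low degrees. We write $h=h^{1,0}$; the values of $h^{0,1}$ and $b_1$ come from the proof of Theorem~\ref{th-FSS}.

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.35}
\small
\begin{tabular}{|c|c|c|c|c|}
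\hline
Type & $b_1$ & $h^{0,1}$ & Zigzags joining degrees $1$ and $2$ & FSS\\
\hline\hline
0 & $2h$ & $h$ & none & $E_1=E_\infty$\\
\hline
I & $2h+1$ & $h+1$ & $(0,1)\to(1,1)\leftarrow(1,0)$ & $E_1=E_\infty$\\
\hline
II & $2h$ & $h+1$ & $(0,1)\to(1,1)$ and its conjugate & $E_1\neq E_2=E_\infty$\\
\hline
III & $2h$ & $h$ & $(0,2)\leftarrow(0,1)\to(1,1)\leftarrow(1,0)\to(2,0)$ & $E_1=E_\infty$\\
\hline
IV & $2h$ & $h$ & $(0,2)\leftarrow(0,1)\to(1,1)$ and its conjugate & $E_1=E_\infty$\\
\hline
\multicolumn{5}{c}{\bf Table 1. The five types of compact pluriclosed threefolds}
\end{tabular}
\end{center}
\medskip

\begin{theorem}\label{th-zigzags}
Let $X$ be a compact complex threefold admitting a pluriclosed metric. If $X$ is of type {\rm 0}, it satisfies the $\partial\db$-lemma. Otherwise, the zigzags of length at least two in $(\Omega^{*,*}(X),\partial,\db)$ are the following ones and their duals:
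\begin{enumerate}
\item[(i)] one copy of each zigzag listed for the type of $X$ in Table~{\rm 1};
\item[(ii)] one copy of $(1,2)\leftarrow(1,1)\to(2,1)$, given by $\db F$, $F$ and $\partial F$;
\item[(iii)] $m$ copies of $(0,2)\to(1,2)\leftarrow(1,1)\to(2,1)\leftarrow(2,0)$;
\item[(iv)] $k-m$ copies of $(1,1)\to(2,1)\leftarrow(2,0)$, and $k-m$ copies of its conjugate.
\end{enumerate}
Here $0\leq m\leq k\leq h^{1,0}$. Moreover, $m=0$ in types {\rm I} and {\rm II}, and $k=h^{1,0}$ in types {\rm II}, {\rm III} and {\rm IV}.
\end{theorem}

\begin{proof}
Let $N^{p,q}$ and $S^{p,q}$ be the kernel and the cokernel of $H^{p,q}_{BC}\to H^{p,q}_A$. The operators $\partial$ and $\db$ induce maps $S^{*,*}\to N^{*,*}$. These spaces vanish for a square and for a zigzag of length one. For a longer zigzag, $S^{*,*}$ consists of the sources of the arrows and $N^{*,*}$ of their targets. Hence $S^{*,*}\oplus N^{*,*}$ is isomorphic to the sum of the zigzags of length at least two. In particular, $(\db,\partial)$ is injective on each $S^{p,q}$, and $N^{*,*}=\partial S^{*,*}+\db S^{*,*}$. By duality, we only need to consider $S^{p,q}$ for $p+q\leq2$.

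Clearly $S^{0,0}=0$, and $N^{3,0}=N^{0,3}=0$ by (c). If $\delta=0$, then $S^{1,0}=S^{0,1}=0$, and $N^{2,1}=N^{1,2}=0$ by Theorem~\ref{th-N}. So there is no zigzag of length at least two.

Let $\delta=1$. Then $S^{1,0}$ and $S^{0,1}$ are spanned by $\alpha$ and $\bar\alpha$, which are mapped to $\sigma,\Theta$ and $\bar\sigma,\bar\Theta$. This gives (i).

Put $k=\dim U$. The elements of $S^{2,0}$ are represented by $\partial$-closed forms, by (c). So $\db$ maps $S^{2,0}$ isomorphically onto $U$, by Lemma~\ref{lem-U}\,(i) and \eqref{eq-sigma-a}. Similarly, $\partial$ maps $S^{0,2}$ isomorphically onto $\overline U$. By Lemma~\ref{lem-U}\,(ii), the map $(\db,\partial)$ identifies $S^{1,1}$ with
$$
\C\,\big([\db F],[\partial F]\big)\oplus R,\qquad\text{where } R\subset\overline U\oplus U.
$$
The first summand gives (ii). By Lemma~\ref{lem-U}\,(iii), applied to the forms $\bar\alpha\wedge a$ and their conjugates, $R$ projects onto both factors. The spaces $R\cap U$ and $R\cap\overline U$ are conjugate; let $k-m$ be their dimension. A complement to their sum in $R$ is the graph of an isomorphism between a complement of $R\cap\overline U$ in $\overline U$ and a complement of $R\cap U$ in $U$. This gives (iii) and (iv). If $\sigma=0$, the forms $\bar\alpha\wedge a$ are $\db$-closed, so $U\subset R$ and $m=0$. The value of $k$ in types II, III and IV is given by Theorem~\ref{th-N}.
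\end{proof}

\begin{corollary}\label{cor-ddbar}
For a pluriclosed metric $F$ on a compact complex threefold $X$, the following conditions are equivalent:
\begin{enumerate}
\item[(i)] $X$ satisfies the $\partial\db$-lemma;
\item[(ii)] $F$ is Hermitian-symplectic;
\item[(iii)] $[d^cF]=0$ in $H^3_{dR}(X,\R)$;
\item[(iv)] $\dim H^{1,0}_A=h^{1,0}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Lemma~\ref{lem-HS} shows that (i) implies (ii). Since $d^cF=i\,dF-2i\,\partial F$, condition (iii) says that $\partial F$ is $d$-exact. If $F+\tau+\bar\tau$ is closed, with $\tau\in\Omega^{2,0}$, then $\partial F=-d\tau$, so (ii) implies (iii). Finally, (iii) implies (iv) by Theorem~\ref{th-torsion}, and (iv) implies (i) by Theorem~\ref{th-zigzags}.
\end{proof}

\begin{corollary}\label{cor-top}
Let $M$ be a closed $6$-manifold such that $b_3(M)=0$ and $x^3=0$ for all $x\in H^2_{dR}(M,\R)$. Then no complex structure on $M$ admits a pluriclosed metric. This applies to every manifold with the real cohomology ring of $S^6$, $S^1\times S^5$ or $S^2\times S^4$.
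\end{corollary}

\begin{proof}
By Corollary~\ref{cor-ddbar}, such a metric would provide a symplectic form on $M$.
\end{proof}

\begin{remark}\label{rem-examples}
All five types occur. K\"ahler threefolds are of type 0. For the other ones, write $\omega^{j\bar k}=\omega^j\wedge\bar\omega^k$, and similarly for other products, and consider the nilmanifolds (see \cite{FPS,COUV}) with complex structure equations
$$
d\omega^1=d\omega^2=0,\qquad d\omega^3=\rho\,\omega^{12}+\omega^{1\bar1}+\lambda\,\omega^{2\bar2},\qquad\text{where } \rho\in\R \text{ and } \rho^2=2\Real\lambda.
$$
By \eqref{eq-beta} the metric $F=i\sum\omega^{k\bar k}$ is pluriclosed, and we can take $\alpha$ to be a multiple of $\omega^3$. The values $(\rho,\lambda)=(0,0)$, $(0,i)$, $(2,2)$ and $(2,2+i)$ give types I, II, III and IV, respectively.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A pluriclosed fourfold with non-degenerate second page}\label{sec-dim4}
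%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent
In this section we show that Theorem~\ref{th-FSS} does not extend to any higher dimension. Consider the complex structure equations
\begin{equation}\label{eq-dim4}
d\omega^1=d\omega^2=d\omega^3=0,\qquad d\omega^4=2\,\omega^{12}+\omega^{1\bar1}+2\,\omega^{2\bar2}+i\,\omega^{3\bar3}.
\end{equation}
They define a $2$-step nilpotent Lie group with a left-invariant complex structure. The coefficients belong to $\Q(i)$, so the group has a lattice by Mal'cev's theorem. Let $Y$ be the corresponding compact quotient.

\begin{proposition}\label{prop-dim4}
The metric $F=i\sum_{k=1}^4\omega^{k\bar k}$ on $Y$ is pluriclosed, and $d_2\colon E_2^{0,2}(Y)\to E_2^{2,1}(Y)$ is not zero.
\end{proposition}

\begin{proof}
Write $e_k=\omega^{k\bar k}$, $\sigma=\partial\omega^4=2\,\omega^{12}$ and $\Theta=\db\omega^4=e_1+2e_2+ie_3$. Then $\bar\Theta=-e_1-2e_2+ie_3$, and $\Theta\wedge\bar\Theta=4\,\omega^{12\bar1\bar2}=\sigma\wedge\bar\sigma$. By \eqref{eq-beta} we get $\partial\db e_4=0$, so $F$ is pluriclosed.

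The forms $\eta_{0,2}=\omega^{\bar4\bar1}$ and $\eta_{1,1}=2\,\omega^{2\bar4}-\omega^{4\bar1}$ satisfy
$$
\db\eta_{0,2}=0,\qquad \partial\eta_{0,2}=(-2e_2+ie_3)\wedge\omega^{\bar1}=-\db\eta_{1,1},\qquad \partial\eta_{1,1}=\omega^2\wedge(4e_1-2ie_3).
$$
Hence $d_2[\eta_{0,2}]=[\partial\eta_{1,1}]$. By \cite{CFGU}, this class vanishes if and only if
\begin{equation}\label{eq-vanish}
\partial\eta_{1,1}=\db\beta_{2,0}+\partial\beta_{1,1},\qquad\text{with }\ \db\beta_{1,1}=0,
\end{equation}
for some forms $\beta_{2,0}$ and $\beta_{1,1}$ on $Y$. To exclude this, consider the closed forms $\psi=\omega^{\bar2}\wedge(e_1-ie_3)$ and $\psi'=\omega^1\wedge(-4e_2+ie_3)$. We have
$$
\Theta\wedge\psi=\bar\sigma\wedge\psi=0,\qquad \sigma\wedge\psi=\Theta\wedge\psi'=-2i\,\omega^1\wedge e_2\wedge e_3,\qquad \bar\Theta\wedge\psi=\bar\sigma\wedge\psi'=2i\,\omega^{\bar2}\wedge e_1\wedge e_3.
$$
Since $\partial e_4=\sigma\wedge\omega^{\bar4}-\omega^4\wedge\bar\Theta$ and $\db e_4=\Theta\wedge\omega^{\bar4}-\omega^4\wedge\bar\sigma$, the $(2,3)$-form $\xi=e_4\wedge\psi$ satisfies $\db\xi=0$ and $\partial\xi=\db(e_4\wedge\psi')$. By Stokes' theorem, \eqref{eq-vanish} would imply $\int_Y\partial\eta_{1,1}\wedge\xi=0$. This is impossible, because $\partial\eta_{1,1}\wedge\xi=-6i\,e_1\wedge e_2\wedge e_3\wedge e_4$.
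\end{proof}

\begin{theorem}\label{th-Popovici}
The equality $E_2(X)=E_\infty(X)$ holds for all compact pluriclosed manifolds $X$ of complex dimension $n$ if and only if $n\leq3$.
\end{theorem}

\begin{proof}
For $n\leq2$ the FSS degenerates at the first page \cite{BHPV}, and the case $n=3$ is Theorem~\ref{th-FSS}. For $n\geq4$, the product of $Y$ and a complex torus of dimension $n-4$ is pluriclosed. It retracts holomorphically onto $Y$, so the FSS of $Y$ is a direct summand of its FSS, and $d_2\neq0$.
\end{proof}

On threefolds the pluriclosed condition coincides with the astheno-K\"ahler condition $\partial\db F^{n-2}=0$. Theorem~\ref{th-FSS} does not extend in that direction either, since Latorre and Ugarte \cite{LU} have found astheno-K\"ahler fourfolds with $E_2\neq E_\infty$. The following possible extension is compatible with Proposition~\ref{prop-dim4}, and we do not know whether it holds.

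\smallskip

\noindent{\bf Question.} Is $E_{n-1}(X)=E_\infty(X)$ for every compact pluriclosed manifold $X$ of complex dimension $n\geq4$?

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The form $\alpha\wedge d\alpha$ is not $\partial\db$-exact in the exceptional case}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent
Here we prove Lemma~\ref{lem-exceptional}. We write $a$ instead of $a_0$, so that $\partial\alpha=0$ and $\db\alpha=\partial\bar\alpha=\Theta=i\,a\wedge\bar a$. The letter $z$ denotes a local holomorphic primitive of $a$. The $(1,0)$-form $\alpha+i\bar z\,a$ is closed, hence holomorphic. We do not change the notation when forms are pulled back to a modification of $X$. We will use the following observation:

\begin{enumerate}
\item[($*$)] If a function defined outside a proper analytic subset of $X$ has differential $c\,a+c'\bar a$, with $c,c'\in\C$, then $c=c'=0$.
\end{enumerate}
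Indeed, locally it differs from $cz+c'\bar z$ by a constant, so it extends to a pluriharmonic function on $X$.

\medskip

\noindent\emph{Step 1. If $f,f'$ are meromorphic functions on $X$ with $\alpha\wedge df\wedge df'=0$, then $df\wedge df'=0$.}

Otherwise $(f,f')$ is a dominant meromorphic map to $\mathbb P^1\times\mathbb P^1$. By resolution of singularities and Stein factorization, we get a smooth modification $X'\to X$ and a surjective holomorphic map $\pi\colon X'\to S$ with connected fibers, where $S$ is a smooth compact surface that is generically finite over $\mathbb P^1\times\mathbb P^1$. Let $\kappa$ be the pull-back to $S$ of a K\"ahler form, and let $S^\circ$ be the set of regular values of $\pi$. The form $\alpha$ vanishes on the fibers over $S^\circ$. Then so do $d\alpha=i\,a\wedge\bar a$ and $a$. Hence the contractions of $\alpha$ and $d\alpha$ with vertical vectors are zero, and $\alpha=\pi^*\alpha_S$ over $S^\circ$.

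The direct image $\pi_*F$ is a $\partial\db$-closed distribution on $S$, hence a constant. Thus $\pi_*\db F=0$, and the theorems of Stokes and Fubini give the contradiction
$$
0<\int_{X'}\Theta\wedge\pi^*\kappa\wedge F=\int_{X'}\alpha\wedge\pi^*\kappa\wedge\db F=\int_{S^\circ}\alpha_S\wedge\kappa\wedge\pi_*\db F=0.
$$

\medskip

Let us call \emph{polar function} a smooth function $g$, defined outside a proper analytic subset of $X$, such that $g+i\bar z$ is meromorphic near every point of $X$. Then $\partial g$ is a closed meromorphic $1$-form on $X$, and $dg=\partial g-i\bar a$.

\medskip

\noindent\emph{Step 2. Let $g$ be a polar function with $\partial g\wedge a=0$. Then there are a smooth modification $X'\to X$ and a holomorphic map $\pi\colon X'\to C$ with connected fibers onto a smooth compact curve, such that $a=\pi^*a_C$ for a holomorphic form $a_C$, and $g$ is constant on the general fibers.}

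We have $\partial g=s\,a$ for a meromorphic function $s$ with $ds\wedge a=0$. By ($*$), $s$ is not constant. Let $\pi$ be the Stein factorization of a resolution of $s\colon X\dashrightarrow\mathbb P^1$. The forms $a$ and $dg=s\,a-i\bar a$ vanish on the general fibers. Finally, for a disc $\Delta\subset C$, any closed holomorphic $1$-form on $\pi^{-1}(\Delta)$ that vanishes on the general fibers descends to a holomorphic form on $\Delta$. This is clear over the regular values. At a critical value the singularity is removable, as one sees by restricting to a holomorphic disc on which $\pi$ is given by $t\mapsto t^m$.

\medskip

\noindent\emph{Step 3. The closed holomorphic $2$-form $\tau=\alpha\wedge a$ is not identically zero.}

Otherwise $\alpha=g\,a$. The function $g$ is polar, because $(g+i\bar z)\,a$ is holomorphic, and $\partial g\wedge a=\partial\alpha=0$. Take $\pi\colon X'\to C$ as in Step 2. Over each disc in $C$ we can choose $z$ to be the pull-back of a primitive of $a_C$, and then $\alpha+i\bar z\,a$ descends to the disc. So $\alpha=\pi^*\alpha_C$ for a smooth form $\alpha_C$ on $C$ with $d\alpha_C=i\,a_C\wedge\bar a_C$. This contradicts Stokes' theorem.

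\medskip

From now on suppose that $\alpha\wedge\Theta=\partial\db\beta$, and put $\rho=\partial\beta$. Then
$$
\db\rho=-\alpha\wedge\Theta=-i\,\bar a\wedge\tau.
$$
The form $\rho\wedge a=\partial(\beta\wedge a)$ is holomorphic, so it vanishes by (c). It follows that $\rho\wedge\Theta=0$, so $\rho\wedge\alpha=\partial(\beta\wedge\alpha)$ is holomorphic and vanishes too. Therefore $\rho=g\,\tau$ outside the zero set of $\tau$. The function $g$ is polar, because $\rho+i\bar z\,\tau$ is holomorphic. Moreover, $\zeta=\partial g$ satisfies $\zeta\wedge\alpha\wedge a=\partial\rho=0$.

\medskip

\noindent\emph{Step 4. We have $\zeta\wedge a=0$.}

Suppose not. Let $\mathcal F$ be the set of meromorphic functions $f$ on $X$ with $df\wedge\zeta\wedge a=0$. For $f\in\mathcal F$ write $df=f_1\,\zeta+f_2\,a$. Differentiating, we see that $f_1,f_2\in\mathcal F$ and $f_{12}=f_{21}$.

The $1$-form $\alpha-g\,a=(\alpha+i\bar z\,a)-(g+i\bar z)\,a$ is meromorphic on $X$, and its product with $\zeta\wedge a$ is zero. So it equals $p\,\zeta+s\,a$ for meromorphic functions $p$ and $s$. Applying $\partial$ we get $dp\wedge\zeta+ds\wedge a=-\zeta\wedge a$. Hence $p,s\in\mathcal F$ and
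\begin{equation}\label{eq-ps}
p_2-s_1=1.
\end{equation}
In particular, $\mathcal F$ contains a non-constant function $f$. As $\alpha\wedge\zeta\wedge a=0$, Step 1 shows that $df\wedge df'=0$ for all $f'\in\mathcal F$. For $f'=f_1$ and $f'=f_2$ this reads $f_1f_{12}=f_2f_{11}$ and $f_1f_{22}=f_2f_{21}$. Since $f_{12}=f_{21}$, we obtain $f_1\,df_2=f_2\,df_1$, that is, $[f_1:f_2]$ is a constant point $[c_1:c_2]\in\mathbb P^1$.

Thus $dp=\tilde p\,(c_1\zeta+c_2a)$ and $ds=\tilde s\,(c_1\zeta+c_2a)$ for some meromorphic $\tilde p$ and $\tilde s$, and \eqref{eq-ps} becomes $c_2\tilde p-c_1\tilde s=1$. Consequently,
$$
d\,(c_2\,p-c_1s-c_1g)=(c_1\zeta+c_2a)-c_1(\zeta-i\bar a)=c_2\,a+i\,c_1\bar a,
$$
which contradicts ($*$).

\medskip

\noindent\emph{Step 5. Conclusion.}

By Step 4 we can apply Step 2 to $g$. Since $\Theta$ is the pull-back of a $2$-form on $C$, we have $\pi_*(\Theta\wedge\xi)=0$ for every $3$-form $\xi$ on $X'$. The identities
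$$
\db(\alpha\wedge\bar\alpha\wedge F)=\Theta\wedge\bar\alpha\wedge F+\alpha\wedge\bar\alpha\wedge\db F,\qquad \partial(\alpha\wedge\bar\alpha\wedge\db F)=\db(\Theta\wedge\alpha\wedge F)
$$
show that the distribution $v=\pi_*(\alpha\wedge\bar\alpha\wedge F)$ satisfies $\db v=\pi_*(\alpha\wedge\bar\alpha\wedge\db F)$ and $\partial\db v=0$. So $v$ is constant, and $\pi_*(\alpha\wedge\bar\alpha\wedge\db F)=0$. The form $g\,a$ is a pull-back from $C$ outside a set of measure zero, hence Fubini's theorem gives
$$
\int_X\rho\wedge\bar\alpha\wedge\db F=-\int_{X'}g\,a\wedge\alpha\wedge\bar\alpha\wedge\db F=0.
$$
On the other hand, by Stokes' theorem and Step 3,
$$
\int_X\rho\wedge\bar\alpha\wedge\db F=\int_X\db\rho\wedge\bar\alpha\wedge F=i\int_X\tau\wedge\bar\tau\wedge F\neq0.
$$
This contradiction proves Lemma~\ref{lem-exceptional}.\qed

\end{document}
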